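# Exponential stabilization of gravity–capillary water waves of arbitrary amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study gravity–capillary water waves damped by the surface pressure $P=\chi\eta_t$. In two dimensions we prove uniform exponential decay of the energy for every smooth $\chi\ge0$, $\chi\not\equiv0$, with no smallness assumption. It suffices that the slope stay bounded and the depth stay bounded below, with arbitrary bounds. In every dimension, under the geometric control condition, we prove that small data give global solutions which decay exponentially.

## 1. Introduction

### Setting

Fix $g,\kappa,h>0$ and a torus $\mathbb T^d=\prod_j\mathbb R/2L_j\mathbb Z$. For $d=1$ write $\mathbb T=\mathbb R/2L\mathbb Z$. The fluid occupies
$$\Omega(t)=\{(x,y):x\in\mathbb T^d,\ -h<y<\eta(t,x)\}.$$
The velocity potential $\phi$ is harmonic, satisfies $\phi_y=0$ on the bottom, and has trace $\psi$ on the surface. Put $\ell=\sqrt{1+|\nabla\eta|^2}$ and
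$$G(\eta)\psi=\ell\,\partial_n\phi|_{y=\eta},\qquad H(\eta)=\operatorname{div}\frac{\nabla\eta}{\ell},\qquad N=\frac{|\nabla\psi|^2}2-\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2\ell^2}.$$
With external pressure $P$, the equations are
$$\eta_t=G(\eta)\psi,\qquad \psi_t+g\eta+N-\kappa H(\eta)+P=c(t).\tag{1}$$
We normalize $\int\eta=\int\psi=0$, which fixes the Bernoulli constant $c(t)$. Solutions that are even in each $x_j$ describe waves in a rectangular tank.

As in [1], a solution is *regular* if $\eta>-h$ and $(\eta,\psi,P)\in C^0_t(H^{s+1/2}\times H^s\times H^{s-1})$ for some $s>2+d/2$. Its energy satisfies
$$E=\frac12\iint_\Omega|\nabla\phi|^2+\frac g2\int\eta^2+\kappa\int(\ell-1),\qquad E'=-\int P\eta_t\,dx.\tag{2}$$

### Previous results

For $d=1$ and $P=\chi\eta_t$, Alazard [1] proved $E(T)\le CE(0)/T$, and hence exponential decay, under the following hypotheses.

* The solution is even, and $\chi=1-m'$ for a special multiplier $m$ equal to $x$ away from the wall $x=L$.
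* One has $\kappa\|m''\|_\infty^2\le g$, which bounds the width of the damping zone from below.
* At all times $\eta\ge-h/2$, $|\eta_x|\le1$, and further smallness conditions hold. These force $|\eta_x|<1/7$ outside the damping zone and restrict the curvature inside it.

Ding and Zhao [8] recently removed the evenness and allowed constant vorticity. They keep the special $\chi$ and the condition on $m''$, and they assume that the solution stays small in $H^{s+1/2}\times H^s$. Conditional results under smallness assumptions are also known for gravity waves [2] and hydroelastic waves [13]. Linear models are studied in [4].

As for existence, [1] announces a lifespan of order $1/\varepsilon$ for data of size $\varepsilon$, and Moon [14] proves local well-posedness for a damped system. Open-loop controllability near rest is due to Alazard, Baldi and Han-Kwan [3], and in higher dimensions to Zhu [18]. To my knowledge, neither decay at large amplitude nor global existence for the feedback system was known.

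### New results

In the first two theorems $d=1$. We fix **arbitrary** numbers $M,h_0>0$ and consider regular solutions with
$$|\eta_x|\le M,\qquad h+\eta\ge h_0.\tag{3}$$
No bound on the energy, velocity or curvature is assumed, and no symmetry.

**Theorem 1 (stabilization).** *Let $\chi\in C^\infty(\mathbb T)$, $\chi\ge0$, $\chi\not\equiv0$. There are $C,\gamma>0$, depending only on $g,\kappa,h,L,M,h_0,\chi$, such that every regular solution with $P=\chi\eta_t$ that satisfies (3) on $[0,T]$ obeys*
$$E(t)\le Ce^{-\gamma t}E(0),\qquad 0\le t\le T.$$

The case $M=1$, $h_0=h/2$, $\chi=1-m'$ already contains the main theorem of [1]. Unlike the constant in [1], ours come from compactness and are not explicit. Theorem 1 follows from the next inequality, which also applies to free waves ($P=0$).

**Theorem 2 (observability).** *Let $\omega\subset\mathbb T$ be a nonempty open interval. There are $T_0,C_0>0$, depending only on $g,\kappa,h,L,M,h_0,\omega$, such that every regular solution satisfying (3) on $[0,T_0]$, with any pressure $P$, obeys*
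$$\max_{[0,T_0]}E\le C_0\mathcal D,\qquad \mathcal D:=\int_0^{T_0}\Big(\|\eta_t\|^2_{L^2(\omega)}+\|P\|_{L^2(\mathbb T)}^2+\Big|\int P\eta_t\,dx\Big|\Big)dt.$$

The last theorem makes assumptions only on the initial data. Let $X^\sigma$, with norm $\|\cdot\|_\sigma$, be the space of pairs $u=(\eta,\psi)\in H^{\sigma+1}\times H^{\sigma+1/2}$ with zero means.

**Theorem 3 (global solutions).** *Let $d\ge1$ and $0\le\chi\in C^\infty(\mathbb T^d)$. Assume that every geodesic of $\mathbb T^d$ meets $\{\chi>0\}$. Let $s\ge3d+15$ be an integer multiple of $3$. There are $\varepsilon_0,C,\gamma>0$ such that, if $\|u^{\rm in}\|_s\le\varepsilon_0$, then (1) with $P=\chi\eta_t$ and $u(0)=u^{\rm in}$ has a unique solution $u\in C([0,\infty);X^{s-1})$. It satisfies*
$$\|u(t)\|_\sigma\le Ce^{-\gamma(1-\sigma/s)t}\|u^{\rm in}\|_s,\qquad t\ge0,\quad 0\le\sigma\le s.$$

By uniqueness, evenness is preserved when $\chi$ is even. So Theorem 3 covers a two-dimensional tank with any damping zone, and a three-dimensional tank damped along two adjacent walls.

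### Method

Theorem 2 uses the compactness–uniqueness scheme (compare [7], and [8] near the flat state), together with multiplier identities of the kind used in [1]. There are two new steps.

The first is a nonlinear rigidity argument (Section 4). If a piece of the surface does not move, Bernoulli's law continues analytically into the fluid as a holomorphic Burgers equation, which we analyse on the bottom. Analytic continuation of free boundary conditions goes back to Lewy [12]. The second step (Section 5) shows that energy cannot hide in oscillations at the surface.

## 2. Identities

In Sections 2–5 we have $d=1$ and (3) holds. We subtract from $P$ its mean, which does not increase $\mathcal D$. We reflect $\phi$ evenly to the domain $\Omega^\#=\{|y+h|<h+\eta\}$ and write
$$v=\phi_x|_{y=-h},\qquad \mathbf n=(-\eta_x,1),\qquad\tau=(1,\eta_x)/\ell.$$
Since $|\eta|\le ML$, the domains $\Omega$ are uniformly bi-Lipschitz to a flat strip. The trace and Poincaré inequalities and interior estimates give
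$$\|\eta\|_{H^1}+\|\psi\|_{H^{1/2}}+\|\phi\|_{H^1(\Omega)}+\|\eta_t\|_{H^{-1/2}}+\|v\|_{C^1}\le C\sqrt E.\tag{4}$$
For smooth $F(x,y)$, Green's formula gives
$$\frac d{dt}\iint_\Omega F=\int F(x,\eta)\eta_t\,dx=\iint_\Omega\nabla F\cdot\nabla\phi.\tag{5}$$
The field $\mathbf J=\big(-\phi_x\phi_y,\frac12(\phi_x^2-\phi_y^2)\big)$ is divergence free, and $\mathbf J\cdot\mathbf n=N$ on the surface. Hence, as in [1], for Lipschitz $\mu(x)$,
$$\int\mu N\,dx=-\iint_\Omega\mu'\phi_x\phi_y+\frac12\int\mu v^2\,dx.\tag{6}$$
In particular $c=\frac1{4L}\int v^2$ and $\|N\|_{H^{-2}}+|c|\le CE$.

**Lemma 4.** *Let $\mathsf K=\nabla\phi\otimes\nabla\phi+\frac12|\nabla\phi|^2\,\mathrm{Id}$. For every smooth vector field $Y$ on $\mathbb T\times\mathbb R$,*
$$\begin{aligned}\frac d{dt}\int\psi\,Y\cdot\mathbf n\,dx={}&\iint_\Omega\big(\nabla Y:\mathsf K+\phi\,\nabla\phi\cdot\nabla\operatorname{div}Y\big)-\frac12\int Y_2(x,-h)v^2\,dx\\&-\kappa\int\nabla Y:(\tau\otimes\tau)\,\ell\,dx-\int(g\eta+P-c)\,Y\cdot\mathbf n\,dx.\end{aligned}\tag{7}$$
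*In single integrals, $Y$ and its derivatives are evaluated at $(x,\eta)$ unless otherwise indicated.*

*Proof.* Direct computation gives, on the surface,
$$\partial_t(Y\cdot\mathbf n)=\eta_t\operatorname{div}Y-\partial_x\big(Y_1(x,\eta)\eta_t\big),\qquad \partial_x\tau=H\mathbf n,$$
$$Y_1\psi_x\eta_t-N\,Y\cdot\mathbf n=\big[(Y\cdot\nabla\phi)\nabla\phi-\tfrac12|\nabla\phi|^2Y\big]\cdot\mathbf n.$$
So, by (1), the left side of (7) equals
$$\int\big[(Y\cdot\nabla\phi+\phi\operatorname{div}Y)\nabla\phi-\tfrac12|\nabla\phi|^2Y\big]\cdot\mathbf n+\kappa\int Y\cdot\partial_x\tau-\int(g\eta+P-c)Y\cdot\mathbf n.$$
Apply the divergence theorem to the first integral and integrate the second by parts. ∎

Finally, (3) and Poincaré's inequality give a constant $c_0>0$ with
$$\mathcal M:=\iint_\Omega\mathsf K_{11}+\kappa\int\Big(1-\frac1\ell\Big)\ge c_0E,\qquad\text{where }\ \mathsf K_{11}=\tfrac32\phi_x^2+\tfrac12\phi_y^2.\tag{8}$$

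## 3. Compactness

Consider regular solutions $(\eta_n,\psi_n,P_n)$ satisfying (3) on compact intervals $I_n$ whose endpoints tend to $\mp\infty$. Let $\epsilon_n^2=\max_{I_n}E_n$, and let $\mathcal D_n$ be the integral in Theorem 2 taken over $I_n$. Call the sequence *quiet* if $\epsilon_n>0$ and $\mathcal D_n=o(\epsilon_n^2)$.

If Theorem 2 fails, a quiet sequence exists. We show that this is impossible.

Fix $0\le\rho\in C_c^\infty(\mathbb R)$ with $\int\rho=1$. For a quiet sequence, (2) gives $E_n/\epsilon_n^2\to1$ uniformly on $I_n$. Thus
$$\liminf\ \epsilon_n^{-2}\int\rho\,\mathcal M_n\,dt\ge c_0.\tag{9}$$

Integrate (7) with $Y=(0,y)$ over $[0,1]$. By (3) and (4), this gives $\int_0^1\iint|\nabla\phi_n|^2\le C(1+\epsilon_n)$. The potential energy is bounded by (3), so $\epsilon_n^2\le C(1+\epsilon_n)$. We may therefore assume that $\epsilon_n\to\epsilon\in[0,\infty)$. A hat denotes division by $\epsilon_n$.

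**Lemma 5.** *Along a subsequence, $\hat\eta_n\to\hat\eta$ locally uniformly and $\hat\psi_n\to\hat\psi$ in $C_{\rm loc}(\mathbb R;L^2)$. Let $\Omega(t)$ be the domain defined by $\eta=\epsilon\hat\eta$, and let $\hat\phi(t)\in H^1(\Omega(t))$ be the harmonic extension of $\hat\psi(t)$.*

*(i) $\hat\phi_n\to\hat\phi$, with all space derivatives, locally uniformly on $\{(t,x,y):(x,y)\in\Omega^\#(t)\}$. For each $t$, $1_{\Omega_n}\hat\phi_n\to1_\Omega\hat\phi$ strongly in $L^2$ and $1_{\Omega_n}\nabla\hat\phi_n\rightharpoonup1_\Omega\nabla\hat\phi$ weakly in $L^2$.*

*(ii) $\hat\eta$ is independent of $t$ on $\omega$, so $D=\Omega(t)\cap\{x\in\omega\}$ is a fixed domain. For every $t$,*
$$\iint_D\nabla F\cdot\nabla\hat\phi=0\quad\text{for all }F\in H^1(D)\text{ that vanish for $x$ near }\partial\omega.\tag{10}$$

*(iii) $1_{\Omega_n}\nabla\hat\phi_n\to1_\Omega\nabla\hat\phi$ strongly in $L^2_{\rm loc}(\mathbb R_t\times\omega\times\mathbb R_y)$.*

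*Proof.* We have the bounds (4), and (1) bounds $\partial_t\hat\psi_n$ in $L^2_{\rm loc}(\mathbb R;H^{-2})$. The first assertion follows from the Arzelà–Ascoli theorem.

(i) Let $t_n\to t$. The harmonic functions $\hat\phi_n(t_n)$ subconverge in $C^\infty_{\rm loc}(\Omega^\#(t))$ to an $H^1$ function. Integration along vertical lines gives
$$\|\hat\psi_n(t_n)-\hat\phi_n(t_n,\cdot,\eta(t,\cdot)-\delta)\|_{L^2}\le C(\delta+o(1))^{1/2}.$$
So every limit has trace $\hat\psi(t)$ and equals $\hat\phi(t)$. This gives the locally uniform convergence and the weak convergence. A layer of thickness $\delta$ below the surface contributes $O(\delta)$ to $\iint\hat\phi_n^2$, which gives the strong convergence.

(ii) We have $\partial_t\hat\eta_n\to0$ in $L^2_{\rm loc}(\mathbb R;L^2(\omega))$. The second equality in (5) then gives (10) for smooth $F$ and almost every $t$. Weak continuity in $t$ and density give the general case.

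(iii) For $0\le\theta\in C_c^\infty(\omega)$,
$$\iint_{\Omega_n}\theta|\nabla\hat\phi_n|^2=\int\theta\hat\psi_n\partial_t\hat\eta_n-\iint_{\Omega_n}\theta'\hat\phi_n\partial_x\hat\phi_n\ \longrightarrow\ -\iint_D\theta'\hat\phi\hat\phi_x$$
in $L^1_{\rm loc}(dt)$. By (10) with $F=\theta\hat\phi$, the limit is $\iint_D\theta|\nabla\hat\phi|^2$. Weak convergence and convergence of norms give (iii). ∎

When $\epsilon>0$ we drop the hats, and write $\eta_0(x)$ for $\eta$ on $\omega$. For the limit, we define $N$ as a distribution by (6), and we put $c=\frac1{4L}\int v^2$.

**Lemma 6.** *If $\epsilon>0$, then $\partial_x\eta_n\to\eta_0'$ in $L^2_{\rm loc}(\mathbb R\times\omega)$, and*
$$\psi_t+N+g\eta_0-\kappa H(\eta_0)=c(t)\quad\text{in }\mathcal D'(\mathbb R\times\omega).\tag{11}$$

*Proof.* Test the second equation of (1) with $\mu_n=\theta(\eta_n-\eta_0)$, where $0\le\theta\in C_c^\infty(\mathbb R\times\omega)$. We have $\mu_n\to0$ uniformly, $\partial_t\mu_n\to0$ in $L^2$, and $\partial_x\mu_n\rightharpoonup0$ weak-$*$ in $L^\infty$.

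By Lemma 5(iii), $1_{\Omega_n}\partial_x\phi_n\partial_y\phi_n$ converges strongly in $L^1$ over $\operatorname{supp}\theta$. So (6) gives $\iint\mu_nN_n\,dx\,dt\to0$. All the other terms except the curvature term clearly tend to zero. Hence the curvature term does too, and
$$\iint\theta\Big(\frac{\partial_x\eta_n}{\sqrt{1+(\partial_x\eta_n)^2}}-\frac{\eta_0'}{\sqrt{1+\eta_0'^2}}\Big)(\partial_x\eta_n-\eta_0')\,dx\,dt\to0.$$
The function $q\mapsto q/\sqrt{1+q^2}$ has derivative bounded below on $[-M,M]$, so the slopes converge strongly. We can now pass to the limit in (1). ∎

## 4. Rigidity

**Proposition 7.** *Suppose $\epsilon>0$. For the limit constructed above, there is an interval $I_b\subset\mathbb T$ such that $\lim_{t\to+\infty}v(t,x)$ exists for every $x\in I_b$.*

*Proof.* The function $w=\phi_x-i\phi_y$ is continuous in $t$ and holomorphic in $z=x+iy$ on the fixed connected open set
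$$\mathcal O=D\cup\{|y+h|<h_0\}\subset\mathbb C/2L\mathbb Z.$$
On the bottom, $w=v$ is real. If $w^2$ is independent of $t$, then so is $v$, by continuity, and we are done. Otherwise choose a real $\rho_0\in C_c^\infty(\mathbb R)$ with
$$\int\rho_0\,dt=0,\qquad W:=\int\rho_0w^2\,dt\not\equiv0\ \text{ in }\mathcal O.$$

**Step 1: the graph of $\eta_0$ contains an analytic arc.** Let $Z$ map the lower half-plane conformally onto $\{y<\eta(0,x)\}$, with $Z(\zeta+2L)=Z(\zeta)+2L$. We use the following classical facts about Lipschitz graphs [9, 10].

* $Z$ extends to a homeomorphism of the closures, and $|\arg Z'|\le\arctan M$.
* Consequently $Z'$, $1/Z'$ and $\log Z'$, as functions of $e^{-i\pi\zeta/L}$, lie in the Hardy space $H^1$ of the disc.
* On the real line, $x(\alpha)=\operatorname{Re}Z(\alpha)$ is absolutely continuous, with $x'=\operatorname{Re}Z'>0$ almost everywhere.

Take a small disc $\mathcal B$ centred at a real point $\alpha_0$ with $x(\alpha_0)\in\omega$, and let $I=\mathcal B\cap\mathbb R$. By (10) and the conformal invariance of the Dirichlet integral, $\Phi=\phi\circ Z$ satisfies the weak Neumann condition on $I$. It therefore extends evenly to a harmonic function on $\mathcal B$. This extension is continuous in $t$, by Lemma 5(i) and the uniform bound on its Dirichlet integral. Thus $\tilde w=(w\circ Z)Z'$ is holomorphic in $\mathcal B$ and real on $I$.

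We now identify $N$. Let $\mu\in C_c^\infty(x(I))$. Choose a smooth $F(x,y)$ that equals $\mu(x)$ near the surface and is supported close to the arc above $\operatorname{supp}\mu$. Since $\operatorname{div}\mathbf J=0$, (6) gives $\langle N,\mu\rangle=\iint_D\nabla F\cdot\mathbf J$.

The flux form of $\mathbf J$ is $\frac12\operatorname{Re}(w^2dz)$. Apply the divergence theorem below the curve $Z(\alpha-i\delta)$ and let $\delta\downarrow0$, using $1/Z'\in H^1$. This gives
$$\langle N,\mu\rangle=\frac12\int_I\mu(x(\alpha))\,\tilde w^2\operatorname{Re}\frac1{Z'}\,d\alpha.$$
So $N$ is a locally integrable function, and $N(t,x(\alpha))=\frac12a(\alpha)\tilde w(t,\alpha)^2$ with $a=|Z'|^{-2}$. Testing (11) with $\rho_0$ gives
$$a\int\rho_0\tilde w^2\,dt=2\int(\rho_0'\Phi+\rho_0c)\,dt\quad\text{a.e. on }I.$$
Both integrals are analytic in $\alpha$, and the first is not identically zero because $W\not\equiv0$. After moving and shrinking $\mathcal B$, the function $a$ therefore agrees almost everywhere on $I$ with a nonvanishing holomorphic function on $\mathcal B$ that is positive on $I$.

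Now $\log|Z'|$ is the Poisson integral of its boundary values. So $\operatorname{Re}(\log Z'+\frac12\log a)$ tends to zero at $I$. By Schwarz reflection, $Z$ extends holomorphically across $I$ with $Z'\ne0$. Hence $\Gamma_0=Z(I)$ is a regular analytic arc, and $w(t,\cdot)$ extends across it to a neighbourhood independent of $t$.

**Step 2: a holomorphic Burgers equation.** Let $\mathsf s$ be arc length on $\Gamma_0$. Extend the unit tangent $p=dz/d\mathsf s$ holomorphically to a neighbourhood of $\Gamma_0$. On $\Gamma_0$ the normal velocity vanishes, and, with primes denoting $d/dz$,
$$\frac d{d\mathsf s}=p\frac d{dz},\qquad \psi_{\mathsf s}=pw,\qquad N=\tfrac12p^2w^2,\qquad H=-ip',\qquad \frac{dy}{d\mathsf s}=\frac{p-p^{-1}}{2i}.$$
Equation (11) now holds classically on $\Gamma_0$. Differentiate it along the arc and divide by $p$:
$$w_t+\tfrac12(p^2w^2)'=R,\qquad R:=-i\kappa p''+\frac{ig}2\big(1-p^{-2}\big).\tag{12}$$
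By the identity theorem, applied to its time-integrated form, (12) holds near $\Gamma_0$.

We claim that $p$ extends meromorphically to $\mathcal O$. Testing (12) with $\rho_0$ gives
$$(p^2W)'=2\int\frac{d\rho_0}{dt}\,w\,dt.$$
The right side has a single-valued primitive on $\mathcal O$, because $\mathcal O$ deformation retracts onto the bottom and $\int v\,dx=0$. So $b=p^2$ extends meromorphically. Integrating (12) over $0\le t\le1$ shows that $p''$ does too. If $p''\not\equiv0$, the formula
$$p''=p\,\frac{2bb''-b'^2}{4b^2}$$
extends $p$. If $p''\equiv0$, then $b$ is a periodic polynomial, so $p$ is constant. This proves the claim.

Thus (12) holds throughout $\mathcal O$, away from the zeros and poles of $p$.

**Step 3: restriction to the bottom.** On $y=-h$ write $p^2=b_1+ib_2$ and $R=R_1+iR_2$. The $b_j$ and $R_j$ are real meromorphic functions of $x$, independent of $t$. Since $v$ is real, (12) splits as
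$$v_t+\tfrac12(b_1v^2)_x=R_1,\qquad \tfrac12(b_2v^2)_x=R_2.$$

*Case $b_2\not\equiv0$.* Take an interval $I_b$ on which all coefficients are regular and $b_2\neq0$. Eliminating $(v^2)_x$ gives
$$v_t=R_1-\frac{b_1R_2}{b_2}-\frac12\Big(b_1'-\frac{b_1b_2'}{b_2}\Big)v^2.$$
For each $x\in I_b$ this is an autonomous scalar ODE. So $v(\cdot,x)$ is monotone. It is bounded by (4), so it converges.

*Case $b_2\equiv0$.* Then $R_2\equiv0$, and on the bottom $p$ is either real everywhere or purely imaginary everywhere. In the second case $R_2=\frac g2(1+|p|^{-2})>0$, which is impossible. So $p$ is real and $R$ is purely imaginary. Hence $R=0$, that is,
$$2\kappa p''=g(1-p^{-2}).$$
This excludes poles of $p$ on the bottom, since at a pole only the left side is unbounded.

Therefore $U=pv$ is bounded on $\mathbb R\times\mathbb T$, is smooth in $x$, and solves $U_t+pUU_x=0$. The characteristics $\dot x=pU$ exist for all $t\in\mathbb R$. Along them, $q=pU_x$ satisfies $\dot q=-q^2$. The only solution of this ODE defined on all of $\mathbb R$ is zero. Thus $U_t=-Uq=0$, and $v$ is independent of $t$. ∎

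## 5. Proof of Theorems 2 and 1

We contradict (9), first for $\epsilon>0$ and then for $\epsilon=0$.

### The case $\epsilon>0$

**Step 1: reduction to a limit at rest.** Choose increasing $n_j$ so that $[0,2j]\subset I_{n_j}$ and $|v_{n_j}-v|\le1/j$ on $[0,2j]\times\mathbb T$. Translate the $n_j$-th solution by $j$ in time. The new sequence is quiet, with the same $\epsilon$. Apply Lemmas 5 and 6 to it and keep the same notation. By Proposition 7, the new limit $v$ is independent of $t$ on $I_b$.

By analytic continuation, the functions $\phi(t)-\phi(t,0,-h)$ are restrictions of a single harmonic function $\phi^0$ on
$$\bigcup_t\Omega^\#(t)=\{|y+h|<h+\eta^*(x)\},\qquad \eta^*=\sup_t\eta(t,\cdot).$$
Here $\eta^*$ is Lipschitz, and $\phi^0$ is bounded in $H^1(\Omega^\#(t))$ uniformly in $t$.

The time-integrated identity (5) passes to the limit. For $0<\delta<h_0$ we may use it with $F=\phi^0(x,y-\delta)$, which is smooth near $\{-h\le y\le\eta^*\}$. Letting $\delta\to0$, by dominated convergence, gives
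$$\int_0^T\!\!\iint_{\Omega(t)}|\nabla\phi^0|^2=\iint_{\Omega(T)}\phi^0-\iint_{\Omega(0)}\phi^0\le C\quad\text{for all }T.$$
Every $\Omega(t)$ contains the strip $-h<y<-h+h_0$. So $\nabla\phi^0$ vanishes there, and hence everywhere. It follows that $\phi=0$ and $\psi=0$. By (5), $\eta=\bar\eta(x)$ is independent of time.

**Step 2: no energy is left at the surface.** The symmetric matrices
$$\Sigma_n(x)=\int\rho(t)\Big(\kappa\ell_n\,\tau_n\otimes\tau_n-\int_{-h}^{\eta_n}\mathsf K_n\,dy\Big)dt$$
are bounded in $L^1(\mathbb T)$. A subsequence converges weak-$*$ to a symmetric matrix $\Sigma$ of measures.

Multiply (7) by $\rho$, integrate in time, and let $n\to\infty$. The terms containing $\psi_n$, $v_n$, $P_n$, $c_n$ or an undifferentiated $\phi_n$ tend to zero. Also, for each $\delta>0$, $\nabla\phi_n\to0$ uniformly for $t\in\operatorname{supp}\rho$ and $-h\le y\le\bar\eta-\delta$. So in the limit $\nabla Y(x,y)$ may be replaced by $\nabla Y(x,\bar\eta(x))$. We obtain
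$$\int\nabla Y(x,\bar\eta):d\Sigma=-g\int\bar\eta\;Y(x,\bar\eta)\cdot(-\bar\eta',1)\,dx.$$
The choices $Y=(\mu(x),0)$ and $Y=(0,\mu(x))$ give
$$\Sigma_{11}'=-g\bar\eta\bar\eta',\qquad\Sigma_{12}'=g\bar\eta.$$
In particular, these two entries are Lipschitz functions. The choice $Y=(\mu(x)y,0)$ gives $\Sigma_{12}-(\bar\eta\Sigma_{11})'=g\bar\eta^2\bar\eta'$, that is,
$$\Sigma_{12}=\bar\eta'\Sigma_{11}.$$
Together these relations show that $\Sigma_{11}^2+\Sigma_{12}^2$ is constant.

On $\omega$, Lemmas 5(iii) and 6 give $\Sigma_{11}=\kappa/\sqrt{1+\bar\eta'^2}$. Hence $\Sigma_{11}^2(1+\bar\eta'^2)=\kappa^2$ almost everywhere on $\mathbb T$. Since $|\bar\eta'|\le M$, the continuous function $\Sigma_{11}$ never vanishes, so it is positive. Then
$$g\int\bar\eta^2=\int\Sigma_{12}'\,\bar\eta=-\int\Sigma_{11}\bar\eta'^2\le0.$$
Thus $\bar\eta=0$ and $\Sigma_{11}\equiv\kappa$. But then
$$\int\rho\,\mathcal M_n\,dt=\int_{\mathbb T}\big(\kappa-(\Sigma_n)_{11}\big)\,dx\to0,$$
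which contradicts (9).

### The case $\epsilon=0$

Here the limit domain is flat. We have $\|N_n-c_n\|_{H^{-2}}=O(\epsilon_n^2)$. Since $1-1/\ell\le|\eta_x|$, we also have $\|(1-1/\ell_n)\partial_x\eta_n\|_{L^1}=O(\epsilon_n^2)$. So the limit solves the linear system
$$\hat\eta_t=|D|\tanh(h|D|)\hat\psi,\qquad\hat\psi_t+g\hat\eta-\kappa\hat\eta_{xx}=0\qquad\text{on }\mathbb R\times\mathbb T.$$
Put
$$\Lambda(k)=\sqrt{(g+\kappa k^2)\,k\tanh(hk)}\tag{13}$$
and $k_j=\pi j/L$. Then $\hat\eta=\sum_{j\ge1,\pm}e^{\pm i\Lambda(k_j)t}a_{j,\pm}(x)$, where $a_{j,\pm}$ is a combination of $e^{ik_jx}$ and $e^{-ik_jx}$. The time frequencies are distinct and nonzero, and $\hat\eta$ is independent of $t$ on $\omega$. Averaging in time against $e^{\mp i\Lambda(k_j)t}$ shows that each $a_{j,\pm}$ vanishes on $\omega$, hence everywhere. So $\hat\eta$, $\hat\psi$ and $\hat\phi$ all vanish.

Choose $0\le\theta\in C_c^\infty(\omega)$ with $\int\theta=2L$, and a periodic $m$ with $m'=1-\theta$. Use (7) with $Y=(m(x),-\theta(x)y)$, integrated against $\rho$.

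We have $\|Y\cdot\mathbf n_n\|_{L^2}=O(\epsilon_n)$. By Lemma 5, the left side, the bottom term, the last term and the term containing $\phi\nabla\phi$ are all $o(\epsilon_n^2)$. Outside $\operatorname{supp}\theta$ we have $\nabla Y:\mathsf K=\mathsf K_{11}$, and by Lemma 5(iii) the kinetic energy above $\operatorname{supp}\theta$ contributes $o(\epsilon_n^2)$. Since $\int m'=0$ and $\eta_x^2/\ell\ge1-1/\ell$, the capillary term is
$$\kappa\int\Big[(1-\theta)\Big(1-\frac1\ell\Big)+\frac{\theta\eta_x^2+\theta'\eta\eta_x}\ell\Big]\ge\kappa\int\Big(1-\frac1\ell\Big)-o(\epsilon_n^2).$$
Therefore $\int\rho\,\mathcal M_n\,dt=o(\epsilon_n^2)$, which contradicts (9). Theorem 2 is proved. ∎

### Proof of Theorem 1

Choose $\omega$ with $\inf_\omega\chi>0$. For $P=\chi\eta_t$, the energy is nonincreasing and
$$\mathcal D\le C\int_0^{T_0}\!\!\int\chi\eta_t^2=C\big(E(0)-E(T_0)\big).$$
Theorem 2 then gives $E(T_0)\le\vartheta E(0)$ with a fixed $\vartheta<1$. Iterate on consecutive intervals of length $T_0$. ∎

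## 6. Proof of Theorem 3

We combine linear decay in $X^0$ with energy estimates for time derivatives, which commute with $\chi$. The use of time derivatives and of the "good unknown" $\xi$ below follows [11, 17].

Let $G_0=|D|\tanh(h|D|)$, let $\Pi$ remove the mean, and let $\|\cdot\|$ be the $L^2$ norm. We use the norms
$$\|u\|_\sigma^2=\||D|^\sigma(g-\kappa\Delta)^{1/2}\eta\|^2+\||D|^\sigma G_0^{1/2}\psi\|^2.$$
The system is $u_t=F(u)$, where
$$F(u)=\Big(G(\eta)\psi,\ \Pi\big[-g\eta+\kappa H(\eta)-N-\chi G(\eta)\psi\big]\Big).$$
Put $A=F'(0)=A_0+A_1$, where
$$A_0u=(G_0\psi,-(g-\kappa\Delta)\eta),\qquad A_1u=(0,-\Pi\chi G_0\psi).$$
The operator $A_0$ is skew-adjoint and elliptic of order $3/2$. The operator $A_1$ has order $1$ and is dissipative on $X^0$. So $A$, with domain $X^{3/2}$, generates a contraction semigroup on $X^0$ and has compact resolvent.

### Linear decay

**Lemma 8.** *There are $C,\gamma>0$ with $\|e^{tA}\|_{X^0\to X^0}\le Ce^{-2\gamma t}$.*

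*Proof.* Under our hypothesis on geodesics the wave equation is observable [5, 16]: for some $T$ and all $z\in L^2$ of mean zero,
$$\|z\|^2\le C\int_0^T\|\sqrt\chi\,e^{it|D|}z\|^2dt.$$
Since $\|e^{it|D|}z-e^{itk}z\|\le t\|(|D|-k)z\|$, we get (compare [6])
$$\|z\|\le C\big(\|\sqrt\chi z\|+\|(|D|-k)z\|\big)\quad\text{for all }k\in\mathbb R.\tag{14}$$

By the Gearhart–Prüss theorem [15], it suffices to bound $\varepsilon=\|(i\lambda-A)u\|_0$ from below, uniformly for $\lambda\in\mathbb R$ and $\|u\|_0=1$. Suppose that $\varepsilon$ is small. Taking the real part of the inner product with $u$ gives $\|\sqrt\chi G_0\psi\|^2\le\varepsilon$.

Put $y=(g-\kappa\Delta)^{1/2}\eta$ and $z=G_0^{1/2}\psi$, so that $\|y\|^2+\|z\|^2=1$. With $\Lambda$ as in (13), the equation gives
$$\|i\lambda y-\Lambda(|D|)z\|\le\varepsilon,\qquad\|(\lambda\pm\Lambda(|D|))(y\pm iz)\|_{H^{-1/2}}\le C\sqrt\varepsilon.\tag{15}$$
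Define $k\ge0$ by $\Lambda(k)=|\lambda|$. Since $\Lambda'(a)\ge c(1+a)^{1/2}$ for $a\ge0$, we have $|\lambda\pm\Lambda(a)|\ge c'(1+a)^{1/2}|a-k|$. Hence
$$\|(|D|-k)y\|+\|(|D|-k)z\|\le C\sqrt\varepsilon.\tag{16}$$
As $y$ and $z$ have mean zero, $k$ is bounded away from zero.

The function $\beta(a)=\sqrt{a\tanh(ha)}$ is Lipschitz on $[0,\infty)$. So
$$\beta(k)\|\sqrt\chi z\|\le\|\sqrt\chi G_0\psi\|+C\|(|D|-k)z\|\le C\sqrt\varepsilon.$$
By (14), $\|z\|\le C\sqrt\varepsilon$. To bound $y$, use the first inequality in (15) on frequencies whose modulus is within $1$ of $k$, and (16) on the others. This gives $\|y\|\le C\sqrt\varepsilon$. Thus $1\le C\varepsilon$. ∎

### The linearized system

We use the following standard facts [11, Chapter 3 and Appendix A], whose proofs are the same on $\mathbb T^d$ as on $\mathbb R^d$. For $s_0>d/2+2$ and $\frac12\le a\le s_0-\frac12$, the map $\eta\mapsto G(\eta)$ is $C^\infty$ from $\{\eta\in H^{s_0}:\eta>-h\}$ to the bounded operators $H^a\to H^{a-1}$. Its derivative is
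$$G'(\eta)[\zeta]\psi=-G(\eta)(B\zeta)-\operatorname{div}(V\zeta),\qquad B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{\ell^2},\quad V=\nabla\psi-B\nabla\eta.$$

For $\dot u=(\zeta,\varphi)$, write $G=G(\eta)$ and put
$$\xi=\varphi-B\zeta,\qquad q=G\xi-\operatorname{div}(V\zeta),\qquad \mathcal L\zeta=g\zeta-\kappa\operatorname{div}\Big[\Big(\frac{\mathrm{Id}}\ell-\frac{\nabla\eta\otimes\nabla\eta}{\ell^3}\Big)\nabla\zeta\Big].$$
Differentiating $F$ gives
$$F'(u)\dot u=\Big(q,\ \Pi\big[-\mathcal L\zeta-V\cdot\nabla\xi-(V\cdot\nabla B)\zeta+Bq-\chi q\big]\Big).\tag{17}$$

Let $r=d+4$. If $u\in X^\sigma$ with $\sigma\ge r$, then $B,V\in H^{\sigma-1/2}\subset C^3$. The facts above, (17) and the Sobolev product rules give:

* **(F1)** For $\sigma\ge r$, $F$ is $C^\infty$ from $\{u\in X^\sigma:\eta>-h\}$ to $X^{\sigma-3/2}$.
* **(F2)** For $\sigma\ge0$, $F'$ is $C^\infty$ from a neighbourhood of $0$ in $X^{\max(\sigma+3,r)}$ to the bounded operators $X^{\sigma+3/2}\to X^\sigma$.

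In particular, for $u$ and $\dot u$ small in $X^r$,
$$\|F(u+\dot u)-F(u)-F'(u)\dot u\|_0\le C\|\dot u\|_r^2\le C\|\dot u\|_0\|\dot u\|_{2r}.\tag{18}$$
For $u$ small in $X^r$, the quadratic form
$$Q_u(\dot u)=\tfrac12\langle\mathcal L\zeta,\zeta\rangle+\tfrac12\langle G\xi,\xi\rangle$$
is uniformly equivalent to $\|\dot u\|_0^2$.

**Lemma 9.** *Let $0\le\nu\le1$, let $u\in C^1_tX^r$ be small in $X^r$, and put $\delta=\|u\|_r+\|u_t\|_r$. Suppose that $\dot u\in C^0_tX^2\cap C^1_tX^0$ solves*
$$\partial_t\dot u=F'(u)\dot u+\nu\Delta\dot u+f.$$
*Then $Q=Q_u(\dot u)$ satisfies $Q'\le C\delta Q+C\|f\|_0\,Q^{1/2}$, with $C$ independent of $\nu$.*

*Proof.* Write $f=(f^1,f^2)$. By (17), with the second equation understood modulo constants,
$$\begin{aligned}\zeta_t&=G\xi-\operatorname{div}(V\zeta)+\nu\Delta\zeta+f^1,\\ \xi_t&=-\mathcal L\zeta-V\cdot\nabla\xi-\chi q+\nu\Delta\xi+2\nu\nabla B\cdot\nabla\zeta-(B_t+V\cdot\nabla B-\nu\Delta B)\zeta+f^2-Bf^1.\end{aligned}$$
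Pair these with $\mathcal L\zeta$ and $G\xi$ respectively. The terms $\pm\langle\mathcal L\zeta,G\xi\rangle$ cancel. The source contributes at most $C\|f\|_0Q^{1/2}$. The following are $O(\delta Q)$: the terms from $\partial_t\mathcal L$ and $\partial_tG$, the zeroth-order term in $\zeta$, and, after integration by parts, $\langle\mathcal L\zeta,\operatorname{div}(V\zeta)\rangle$. Three contributions remain.

*Transport.* Let $\Xi$ be the harmonic extension of $\xi$. The field $Y=\big(V,\frac{y+h}{\eta+h}V\cdot\nabla\eta\big)$ is tangent to the surface and the bottom. Hence
$$\langle G\xi,V\cdot\nabla\xi\rangle=\iint\nabla\Xi\cdot\nabla(Y\cdot\nabla\Xi)=\iint\nabla Y:\big(\nabla\Xi\otimes\nabla\Xi-\tfrac12|\nabla\Xi|^2\mathrm{Id}\big)=O(\delta Q).$$

*Damping.* We have $-\langle G\xi,\chi q\rangle\le\frac14\int\chi\,|\operatorname{div}(V\zeta)|^2\le C\delta Q$.

*Viscosity.* Let $\mathcal Z=\|\nabla\zeta\|_{H^1}+\|\nabla\xi\|_{H^{1/2}}$. The commutators $[\partial_j,\mathcal L]:H^1\to H^{-1}$ and $[\partial_j,G]=G'(\eta)[\partial_j\eta]:H^{1/2}\to H^{-1/2}$ have norm $O(\|u\|_r)$. After one integration by parts, the remaining terms containing $\nu$ are at most
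$$-c\nu\mathcal Z^2+C\nu\|u\|_r\mathcal ZQ^{1/2}\le C\delta Q.\qquad∎$$

### Uniform bounds for a regularized system

For $0<\nu\le1$ consider
$$u_t=F(u)+\nu\Delta u$$
with smooth data that are small in $X^s$. The nonlinearity loses $3/2<2$ derivatives. So Duhamel's formula for the heat semigroup and (F1) give a local solution, which continues as long as $\|u\|_s$ stays small. Bootstrapping in the same formula shows that it is smooth in $(t,x)$.

Write $s=3K/2$. Then $K$ is even and $K\ge2r+2$, so $r+K\le s-1$. Put $u_k=\partial_t^ku$ and
$$S_k=\sum_{j\le k}\|u_j\|_{s-3j/2},\qquad S=S_K,\qquad \mathcal E=\sum_{k\le K}Q_u(u_k).$$
We work on a time interval $[0,T]$ on which $S\le\varepsilon_1$, for a small $\varepsilon_1$. Both $\varepsilon_1$ and all constants below are independent of $\nu$.

For $0\le k\le K$ we have
$$\partial_tu_k=F'(u)u_k+\nu\Delta u_k+f_k.$$
Here $f_0=F(u)-F'(u)u$. For $k\ge1$, $f_k$ is a linear combination of terms $F^{(j)}(u)[u_{k_1},\dots,u_{k_j}]$ with $j\ge2$, $k_1\ge\dots\ge k_j\ge1$ and $\sum k_i=k$. Note that $k_1\le k-1$, and $k_i\le K/2$ for $i\ge2$.

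**Step 1: $S^2$ is equivalent to $\mathcal E$.** Let $k\le K-1$ and $\sigma=s-3(k+1)/2\ge0$. We claim that
$$\|\partial_t^k(F(u)-Au)\|_\sigma\le CS_k^2.\tag{19}$$
For $k=0$ this follows from (F1). For $k\ge1$ it follows from (F2), because $S_k$ controls $u_k$ and $u_{k_1}$ in $X^{\sigma+3/2}$, and controls $u$ and the $u_{k_i}$ with $i\ge2$ in $X^{\max(\sigma+3,r)}$.

Since $A_0$ is skew-adjoint and commutes with $\Delta$, we have $\|(A_0+\nu\Delta)\dot u\|_\sigma\ge\|A_0\dot u\|_\sigma$. Absorbing $A_1$ by interpolation gives
$$\|\dot u\|_{\sigma+3/2}\le C\big(\|(A+\nu\Delta)\dot u\|_\sigma+\|\dot u\|_0\big).$$
Apply this to $(A+\nu\Delta)u_k=u_{k+1}-\partial_t^k(F(u)-Au)$ for $k=K-1,\dots,0$. We get $S\le C\mathcal E^{1/2}+CS^2$, and so $S^2\le C\mathcal E$. The reverse inequality is clear.

**Step 2: growth of $\mathcal E$.** We have $u_j=\Psi_j(u)$, where $\Psi_0(u)=u$ and $\Psi_{j+1}(u)=\Psi_j'(u)(F(u)+\nu\Delta u)$. By (F1), $\Psi_j$ is a polynomial in $\nu$ whose coefficients are smooth near $0$ from $X^{r+2j}$ to $X^r$ and vanish at $0$. Hence
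$$\|u_j\|_r\le C\|u\|_{s-1}\quad\text{for }j\le K/2.$$
By (F2) with $\sigma=0$, it follows that $\|f_k\|_0\le C\|u\|_{s-1}S$ for all $k\le K$. Lemma 9, Step 1 and interpolation now give
$$\mathcal E'\le C\|u\|_{s-1}\,\mathcal E\le C\|u\|_0^{1/s}\,\mathcal E.\tag{20}$$

**Step 3: decay in $X^0$.** Lemma 8, Duhamel's formula and (18) give
$$\|u(t)\|_0\le Ce^{-2\gamma t}\|u(0)\|_0+C\int_0^te^{-2\gamma(t-t')}\big(\varepsilon_1\|u(t')\|_0+\nu\big)dt'.$$
For $\varepsilon_1$ small, Gronwall's lemma yields
$$\|u(t)\|_0\le C\big(e^{-\gamma t}\|u(0)\|_0+\nu\big).\tag{21}$$
So $\int_0^t\|u\|_0^{1/s}\le C$ for $t\le\nu^{-1/s}$. By (20),
$$S(t)\le C_1S(0)\quad\text{for }t\le\min(T,\nu^{-1/s}).\tag{22}$$
By continuity, if $C_1S(0)\le\varepsilon_1/2$, the solution exists and satisfies (21) and (22) on all of $[0,\nu^{-1/s}]$.

### Existence and uniqueness

Take smooth data $u^{\rm in}_n\to u^{\rm in}$ in $X^s$. For fixed $n$, the values $u_k(0)=\Psi_k(u_n^{\rm in})$ are polynomials in $\nu$. At $\nu=0$, (19) and induction on $k$ give $S(0)\le C\|u_n^{\rm in}\|_s$. We can therefore choose $\nu_n\to0$ so that $S(0)\le C\|u^{\rm in}\|_s+o(1)$.

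If $\varepsilon_0$ is small, the corresponding solutions exist on $[0,\nu_n^{-1/s}]$. They are bounded in $X^s$, and their time derivatives are bounded in $X^{s-3/2}$. A subsequence converges in $C_{\rm loc}([0,\infty);X^{s-1})$. By (F1), the limit solves $u_t=F(u)$. By (21) and (22),
$$\|u(t)\|_0\le Ce^{-\gamma t}\|u^{\rm in}\|_0,\qquad\|u(t)\|_s\le C\|u^{\rm in}\|_s.$$
Interpolation gives the stated estimate.

Finally, let $u+\dot u\in C([0,T];X^{s-1})$ be another solution with the same data. As long as $\dot u$ is small in $X^r$, (18) shows that $\partial_t\dot u=F'(u)\dot u+f$ with $\|f\|_0\le C\|\dot u\|_0$. Lemma 9 with $\nu=0$, Gronwall's lemma and continuity give $\dot u=0$. ∎
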